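# Quasi-homogeneous isolated symplectic singularities with trivial local fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in all dimensions, the conical isolated symplectic singularities with trivial local fundamental group on which a reductive group acts with a dense orbit. Besides minimal nilpotent orbit closures and the 4-dimensional family of Bellamy–Bonnafé–Fu–Juteau–Levy–Sommers, there are two further families and one exception, of dimension 6. The construction of the exception also gives isolated symplectic singularities of dimensions 6 and 8 with trivial local fundamental group and no continuous symmetry.

## 1. Introduction

The local fundamental group of an isolated symplectic singularity is finite [Br], so the basic case is the one where it is trivial. Beauville [Be, (4.3)] asked for examples other than the minimal nilpotent orbit closures $\overline{\mathcal O}{}^{\mathfrak g}_{\min}$ with $\mathfrak g\not\simeq\mathfrak{sp}_{2n}$. His question was answered as follows.

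**Theorem 1.1** ([BBFJLS]). *For each $d\ge5$, a certain $\mathbf{GL}_2$-orbit closure $\mathcal Y(d)\subset\mathfrak{sl}_2\oplus\mathrm{Sym}^d\mathbb C^2$ is a 4-dimensional isolated symplectic singularity with trivial local fundamental group. These singularities are pairwise non-isomorphic, and none is a minimal nilpotent orbit closure.*

More examples are now known. Namikawa [Na1] gave hypertoric ones in every even dimension $\ge4$, and Berry [Ber] found another in dimension 4. Related examples occur in 3-Sasakian geometry [BGP]. Hanany–Kumaran–Liu–Schedler [HKLS] obtained three series of isolated singularities as Hamiltonian reductions by $\mathbf{SL}_2$. On the side of classification, Beauville [Be] treated the case of a smooth projective tangent cone, and Dancer–Swann [DS] treated 3-Sasakian links of cohomogeneity one under their automorphisms. There is also a list for Coulomb branches of unitary quivers, conditional on the decay and fission conjecture [BLSS].

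Like a minimal orbit closure, $\mathcal Y(d)$ contains a dense orbit of a reductive group. We determine all examples with this property.

By a *cone* we mean a normal affine variety $X$ of dimension $2n\ge4$ with a $\mathbb C^\times$-action contracting it to a point $0$, such that $X^\circ=X\setminus\{0\}$ is smooth and carries a symplectic form $\omega$ of positive weight. Then $(X,0)$ is a symplectic singularity [Be, (1.2)], with local fundamental group $\pi_1(X^\circ)$. The cone is *quasi-homogeneous* if $G\times\mathbb C^\times$ has a dense orbit, for some connected reductive group $G$ preserving $\omega$ and commuting with $\mathbb C^\times$. We need three constructions.

- $\mathcal H(n,a)$ is the Hamiltonian reduction of $T^*\mathbb C^{n+1}$ by $\mathbb C^\times$ with weights $(1,\dots,1,a)$. It is one of the examples of [Na1].
- $\mathcal W(m)$ is the Hamiltonian reduction of $(\mathbb C^2\otimes\mathbb C^m)\oplus\mathrm{Sym}^3\mathbb C^2$ by $\mathbf{SL}_2$. It is the singularity $gSO(m)$ of [HKLS].
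- $\mathcal Y(2,3)$ is an orbit closure in $\mathfrak{sl}_2^2\oplus(\mathrm{Sym}^2\mathbb C^2\otimes\mathrm{Sym}^3\mathbb C^2)$, defined in §2.A.

**Theorem 1.2.** *Up to isomorphism of varieties, the quasi-homogeneous cones with trivial local fundamental group are exactly:*

(a) *$\mathbb C^{2n}$, and $\overline{\mathcal O}{}^{\mathfrak g}_{\min}$ for $\mathfrak g$ simple and not symplectic;*

(b) *$\mathcal H(n,a)$ for $n,a\ge2$, of dimension $2n$;*

(c) *$\mathcal Y(d)$ for $d\ge5$, of dimension $4$;*

(d) *$\mathcal W(m)$ for $m\ge4$, of dimension $2m-2$;*

(e) *$\mathcal Y(2,3)$, of dimension $6$.*

The proof compares two integers attached to a closed orbit in the projectivized zero fibre of the moment map: a degree $k$ and a pole order $D$. Smoothness of $X^\circ$ bounds $k$ from above. The geometry of the divisor where the Casimir function vanishes bounds $D$ in terms of $k$, and root combinatorics bounds $D$ from below. The local analysis in §5.A follows Knop's treatment of symplectic representations [Kn], and §4 is in the spirit of Brylinski–Kostant [BK].

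All the examples of dimension $\ge6$ that we have found in the literature have a symplectic torus action. Our second result shows that this is not a general fact.

**Theorem 1.3.** *In dimensions $6$ and $8$ there are isolated symplectic singularities with trivial local fundamental group whose germs admit no non-trivial symplectic $\mathbb C^\times$-action.*

We expect $\mathcal Y(2,3)$ to be the Coulomb branch $\mathcal J_{2,3}$ of Bourget–Grimminger [BG], and the varieties $\mathcal Y(1,\dots,1)$ of §2 to be the Moore–Tachikawa varieties of $\mathbf{SL}_2$ [MT]. Neither identification is proved or used here.

**Convention, notation.** We work over $\mathbb C$ and put $U=\mathbb C^2$. The ring $R=\mathbb C[X]$ is graded so that $\omega$ has weight 2; degrees may a priori be rational. We identify $\mathfrak g$ with $\mathfrak g^*$ by a rational positive invariant form. The moment map $\mu:X\to\mathfrak g$ has degree 2.

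A *covariant* is a $G$-equivariant map to a $G$-module. Its coordinate along a vector of weight $\varpi$ is said to have weight $\varpi$. We write $V_\chi$ for the simple module with highest weight vector $v_\chi$, and $\doteq$ for equality up to a non-zero constant.

We freely use that fixed loci of reductive groups in a symplectic manifold are symplectic, and that the components of the singular locus of a Poisson variety are Poisson subvarieties.

## 2. The varieties $\mathcal Y(d_1,\dots,d_r)$ and $\mathcal W(m)$

### 2.A. Orbit closures

Let $\mathbf d=(d_1,\dots,d_r)$ be positive integers with sum $|\mathbf d|$, let $V=\bigotimes\mathrm{Sym}^{d_i}U$, and let
$$\mathcal A=\{(v,w,t)\in U^r\times U^r\times\mathbb C\mid \det(v_i,w_i)=d_it\text{ for all }i\}.$$
The torus $(\mathbb C^\times)^r$ acts by $(z_iv_i,z_i^{-1}w_i)$. Let $T_0$ be the kernel of $z=\prod z_i^{d_i}$, and let $\sigma(v,w,t)=(w,v,-t)$. Put
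$$\mu_i=v_iw_i\in\mathrm{Sym}^2U\simeq\mathfrak{sl}_2,\qquad u_+=\bigotimes v_i^{d_i},\qquad u_-=\bigotimes w_i^{d_i},\qquad b=\frac{u_+-u_-}{t}.$$
We define $\mathcal Y=\mathcal Y(\mathbf d)\subset\mathfrak{sl}_2^r\oplus V$ as the closure of the image of $(\mu,b)$. For $r=1$ this is the variety of Theorem 1.1. It has a dense orbit under $\mathbf{SL}_2^r\times\mathbb C^\times$, where $\mu$ has degree $2$ and $b$ has degree $|\mathbf d|-2$. Put $f=t^2\doteq\det\mu_i$.

Grade $A=\mathbb C[\mathcal A]^{T_0}$ by the powers of $z$. Then $A_0=\mathbb C[\mu]\oplus t\,\mathbb C[\mu]$. Since $\mu_1$ acts on $u_\pm$ by opposite non-zero multiples of $t$, two things follow. For $l>0$, the space $A_l$ is spanned over $\mathbb C[\mu]$ by the monomials of degree $l$ in $u_+$. Also, $u_++u_-$ is regular on $\mathcal Y$.

Hence $\{f\ne0\}\subset\mathcal Y$ is the quotient of $\{t\neq0\}\subset\mathcal A$ by $T_0$ and $\sigma$. It is smooth of dimension $2r+2$, and $\sum\det(dv_i,dw_i)$ induces on it a symplectic form with moment map proportional to $\mu$.

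**Proposition 2.1.** *The variety $\mathcal Y$ is normal. The open set $\mathcal Y^\sharp$ where all the $\mu_i$ are non-zero has complement of codimension $\ge2$.*

*Proof.* It suffices to show that a function $\varphi$ on the normalization of $\mathcal Y^\sharp$ lies in $\mathbb C[\mathcal Y]$. Write $\varphi=\sum_{|i|\le l}\varphi_i\in A[1/t]^\sigma$, and argue by induction on $l$. Let $o$ be the pole order of $\varphi$ along the prime divisor $t=0$, and suppose that $o>0$.

Let $p\in\mathcal A$ be a point with $t=0$ and $u_+=u_-\ne0$. Along every arc through $p$ transverse to $t=0$, the map $(\mu,b)$ converges in $\mathcal Y^\sharp$. So $t^o\varphi$ vanishes to order $\ge o$ at $p$. For general $v$, the restriction of $t^o\varphi$ to the points $(z_iv_i,z_i^{-1}v_i,0)$ is thus a non-zero Laurent polynomial in $z$, with exponents in $[-l,l]$, vanishing to order $\ge o$ at both $z=\pm1$. Therefore $o\le l$.

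If $l=0$, we get $\varphi\in A_0^\sigma=\mathbb C[\mu]$. Otherwise $t^l\varphi_l=Q(\mu,u_+)$ with $Q$ homogeneous of degree $l$ in $u_+$, and the induction applies to $\varphi-Q(\mu,b)$. ∎

**Lemma 2.2.** (a) *If $|\mathbf d|=1$ then $\mu$ and $b$ vanish nowhere. If $|\mathbf d|=2$ then $b$ lies on a quadric $(b,b)=\mathrm{const}\neq0$. If $|\mathbf d|=3$ then $\mathcal Y\simeq V$.*

(b) *If $|\mathbf d|\ge3$ and $\mu=0$, then $b$ has the form $\bigotimes l_i^{d_i}$ with $l_i\in U$.*

*Proof.* (a) For $|\mathbf d|=1$ we have $\det(v,b)\det(w,b)=1$. For $|\mathbf d|=2$ we have $(b,b)=-2(u_+,u_-)/t^2$, a non-zero constant. For $|\mathbf d|=3$, contracting two pairs of indices in $b\otimes b$ gives a non-zero multiple of $\mu_i$, and $\dim V=2r+2$.

(b) Such tensors are cut out by quadrics $Q$. The function $Q(b)=-2Q(u_+,u_-)/t^2$ has $z$-degree zero. By the previous proof it is a polynomial in $\mu$, homogeneous of degree $|\mathbf d|-2>0$. ∎

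### 2.B. Singular locus

Let $\mathcal Y(\emptyset)$ be the surface $\alpha^2-f\beta^2=4$, where $\alpha=z+z^{-1}$ and $\beta=(z-z^{-1})/t$. This is the smooth surface used in [BBFJLS, §4]. Its residue form is a multiple of $dt\wedge dz/z$, and $f$ is a submersion on it.

**Proposition 2.3.** *Let $\mathbf d'=(d_1,\dots,d_{r-1})$. Near a point with $\mu_r\ne0$, the variety $\mathcal Y(\mathbf d)$ with its form is étale locally the product of $\mathcal Y(\mathbf d')$ and a smooth symplectic surface.*

*Proof.* Write $\mu_r=qx^2+exy+Qy^2$ in a basis $x,y$ of $U$. We may assume $q\neq0$ at the point. Let $B$ be the Borel subgroup of the last $\mathbf{SL}_2$ with Hamiltonians $q$ and $e$, and let $S=\{q=1,\ e=0\}$. Then $B\times S\to\{q\ne0\}$ is an étale double cover. The moment map of $B$ is constant on $S$, so the form pulls back to the sum of its restriction to $S$ and a symplectic form on $B$.

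On $S\cap\{f\ne0\}$, use $T_0$ to arrange $v_r=x-\tau y$ and $w_r=x+\tau y$, where $2\tau=d_rt$. The component of $b$ along $x^{d_r-i}y^i$ is then a non-zero multiple of $\tau^ib'$ for even $i$, and of $\tau^{i-1}(u'_++u'_-)$ for odd $i$. Also $\det(dv_r,dw_r)=0$. So $S\simeq\mathcal Y(\mathbf d')$, compatibly with the forms. For $r=1$, the same computation with $v_1=z_1(x-\tau y)$ and $w_1=z_1^{-1}(x+\tau y)$ gives $\mathcal Y(\emptyset)$. ∎

In particular $\mathcal Y^\sharp$ is smooth and symplectic. By Proposition 2.1, the form extends to a symplectic form on the whole smooth locus.

**Corollary 2.4.** *The variety $\mathcal Y(2,3)$ is smooth away from $0$. At a singular point of $\mathcal Y(1,1,1,1,1)$, we have $b=0$ and at most one $\mu_i$ is non-zero. At a point of $\mathcal Y(1,1,1,1,1)$ with $b=0$, at most two $\mu_i$ are non-zero.*

*Proof.* A Poisson subvariety contained in $\mu^{-1}(0)$ is fixed pointwise by $\mathbf{SL}_2^r$, so it is the origin. By Proposition 2.3 and Lemma 2.2, it follows by induction that $\mathcal Y(\mathbf d)$ is smooth for $|\mathbf d|\le3$. It follows in turn that $\mathcal Y(2,3)$ and $\mathcal Y(1,1,1,1)$ are smooth away from $0$. One more application of Proposition 2.3 gives the second statement. The third follows from the formulas for $b$ on the slices and Lemma 2.2(a). ∎

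### 2.C. Local fundamental group

**Lemma 2.5.** *Let $f$ be a homogeneous function of positive degree on a cone $X$. If $\{f=1\}$ is connected and simply connected, and $f$ has a simple zero on $X^\circ$, then $\pi_1(X^\circ)=1$.*

*Proof.* The map $f:\{f\ne0\}\to\mathbb C^\times$ is a fibre bundle, so it induces an isomorphism on $\pi_1$. A small loop around a simple zero therefore generates $\pi_1(\{f\ne0\})$. This group surjects onto $\pi_1(X^\circ)$, where the loop is trivial. ∎

**Proposition 2.6.** *The variety $\mathcal Y(2,3)$ is a quasi-homogeneous cone with trivial local fundamental group. Its singularity is not isomorphic to any other in Theorem 1.2.*

*Proof.* Here $T_0$ is connected, so $\{f=1\}=\mathbf{SL}_2^2/T_0$ is simply connected. The function $f$ is a submersion on $\mathcal Y^\sharp$, so Lemma 2.5 applies. The generators have degrees 2 and 3, so the embedding dimension is $6+12=18$. The other singular cones of dimension 6 in the list have embedding dimension $14$, $15$, at least $21$ for $\mathcal H(3,a)$, and at least $22$ for $\mathcal W(4)$. ∎

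### 2.D. The varieties $\mathcal W(m)$

We reprove what we need about these varieties of [HKLS]. Let $M$ be the zero fibre of the moment map $(v,c)\mapsto vv^*+\mathrm{Hess}(c)$ on $(U\otimes\mathbb C^m)\oplus\mathrm{Sym}^3U$, so that $\mathcal W(m)=M/\!\!/\mathbf{SL}_2$.

**Proposition 2.7.** *For $m\ge4$, the variety $\mathcal W(m)$ is a cone with trivial local fundamental group. It is quasi-homogeneous under any connected reductive $G\subset\mathbf{SO}_m$ which is transitive on the pairs $(z_+,z_-)$ of isotropic vectors with $(z_+,z_-)=1$.*

*Proof.* A closed orbit has reductive stabilizer. If this stabilizer is non-trivial, it contains a semisimple element $\ne1$, so $v=0$. Then $\mathrm{Hess}(c)=0$, so $c$ is a cube and is unstable. Thus the non-zero closed orbits are free, and $\mathcal W(m)^\circ$ is smooth and symplectic.

The unstable points of $M$ have the form $(l\otimes z,\,l^2l')$, subject to one equation, so they form a set of dimension $m+2$. Hence $M$ is a normal complete intersection of dimension $2m+1$, in which this set has codimension $\ge3$. By purity [SGA2, X.3.4], its complement has no non-trivial finite étale cover. The same then holds for $\mathcal W(m)^\circ$, whose fundamental group is finite [Br].

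Finally, a general $c$ is equivalent to $x^3+y^3$ under $\mathbf{SL}_2\times\mathbb C^\times$. Then $v$ is a pair of isotropic vectors with a prescribed non-zero product. ∎

The cones $\mathcal H(n,a)$ have trivial local fundamental group by [Na1, Proposition 1], and are quasi-homogeneous under $\mathbf{SL}_n$. With [Be] and Theorem 1.1, this shows that every variety listed in Theorem 1.2 has the stated properties.

## 3. Singularities without symmetries

Let $\mathcal Y=\mathcal Y(1,1,1,1,1)$, of dimension 12. Its singular locus has codimension $\ge4$, so it has symplectic singularities and is Cohen–Macaulay [Be, (1.2), (1.3)]. For $\varepsilon\in\{0,1\}$ put
$$M_\varepsilon=\{(y,z)\in\mathcal Y\times U^\varepsilon\mid\mu_1+\dots+\mu_5+z^2=0\},\qquad X_\varepsilon=M_\varepsilon/\!\!/\mathbf{SL}_2,$$
for the diagonal action. We prove Theorem 1.3 for $X_\varepsilon$, which has dimension $6+2\varepsilon$.

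• *First step: non-zero closed orbits are free and avoid the singular locus of $\mathcal Y$.* If $y$ is singular, then $b=0$ and the only $\mu_i$ that may be non-zero equals $-z^2$. So $(y,z)$ is unstable.

Suppose next that a semisimple $g\neq1$ fixes $(y,z)$, so that $z=0$. If $g=-1$, then $b=0$. At most two $\mu_i$ are then non-zero, and they are opposite and nilpotent, so the point is unstable. If $g$ is not central, the $\mu_i$ lie in one Cartan subalgebra and agree up to sign. Five such elements sum to zero only if $\mu=0$. By Lemma 2.2, $b$ is then a product of five eigenvectors of $g$. It has odd weight, so it is unstable.

Thus $M_\varepsilon$ is a principal bundle over $X_\varepsilon^\circ$, which is smooth and symplectic.

• *Second step: normality.* At an unstable point there is $l\in U$ with all $\mu_i\in\mathbb Cl^2$ and $z\in\mathbb Cl$. If exactly $s$ of the $\mu_i$ vanish, the fibre of $\mu$ has dimension $\le s+1$, by Proposition 2.3 and Lemma 2.2. For $s\le4$, the data $(\mu,z)$ vary in dimension at most $5-s+\varepsilon$. So the unstable locus has dimension at most $6+\varepsilon$.

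Hence $M_\varepsilon$ is a complete intersection in $\mathcal Y\times U^\varepsilon$, of dimension $9+2\varepsilon$, and is smooth in codimension 2. It is therefore normal, and so is $X_\varepsilon$.

• *Third step: fundamental group.* The set $\{f=1\}\subset X_\varepsilon$ is the quotient, by the connected group $T_0\times\mathbf{SL}_2$, of
$$\Big\{(v,w,z)\ \Big|\ \det(v_i,w_i)=1,\ \textstyle\sum v_iw_i+z^2=0\Big\}.$$
This variety is smooth of pure dimension $12+2\varepsilon$. Project it to $(v,z)$. Where at least three of the lines $\mathbb Cv_i$ are distinct, the $v_i^2$ span $\mathrm{Sym}^2U$, and the projection is an affine bundle. Its base is simply connected, being the complement of a subset of codimension 3 in $(U\setminus0)^5\times U^\varepsilon$. The rest of the variety has dimension at most $10+2\varepsilon$. So $\{f=1\}$ is connected and simply connected.

Choose five pairwise non-proportional nilpotent $\mu_i$ with sum zero, and take $z=0$. At such a point $(f,\sum\mu_i)$ is a submersion on $\mathcal Y^\sharp$. So $f$ has a simple zero on $X_\varepsilon^\circ$, and Lemma 2.5 applies.

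• *Last step: symmetries.* The generators $z$, $\mu$, $b$ have degrees $1$, $2$, $3$. There is no invariant of degree 2, and $-1$ acts by $-1$ in odd degrees. So the maximal ideal $\mathfrak m$ of $0\in X_\varepsilon$ begins in degree at least 4. In particular the bracket vanishes at $0$, which is therefore a singular point.

Every Hamiltonian vector field on the germ raises degrees, so it acts nilpotently on $\mathfrak m/\mathfrak m^2$. A symplectic $\mathbb C^\times$-action on the germ is Hamiltonian, because the link is simply connected. It is thus trivial on $\mathfrak m/\mathfrak m^2$, and hence trivial. ∎

## 4. Cones with finite moment map

From now on, $X$ is a cone which is **singular** at $0$ and has $\pi_1(X^\circ)=1$. Since $\{0\}$ is a Poisson subvariety, $\{R_1,R_1\}=0$. Also, a function whose divisor is even is a square.

**Lemma 4.1.** *Let $e,h,e'$ be the standard Hamiltonians of a non-trivial action of $\mathbf{SL}_2$ commuting with $\mathbb C^\times$. Then the Casimir function is non-zero, and the divisor of $e$ is reduced.*

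*Proof.* The set $\{e=h=e'=0\}$ contains no divisor. Along one, the orbits would have dimension $\le1$ and so would be points, whereas the fixed locus is symplectic.

If the Casimir function is zero, then $h^2\doteq ee'$. So $e$ has even divisor, and $e=u^2$ with $u\in R_1$. Put $u'=\{e',u\}\in R_1$. Then $\{e,u'\}\doteq u$, so $\{u,u'\}\ne0$, a contradiction.

If $e$ vanishes to order $\ge2$ along a prime divisor $E$, then $h\doteq\{e,e'\}$ vanishes on $E$. So $E$ is a component of the zero set of the Casimir function. It is therefore $\mathbf{SL}_2$-stable, and $e'$ vanishes on it too. This was excluded above. ∎

For a long root $\gamma$ of a simple factor of $G$, the *Kazhdan degree* of a homogeneous function of weight $\varpi$ is $\deg-\langle\varpi,\gamma^\vee\rangle$. It defines a one-parameter group for which $\omega$ has weight 2. So the tangent weights at a fixed point in $X^\circ$ are symmetric about 1. Let $e$ be the coordinate of $\mu$ of weight $\gamma$, which has Kazhdan degree 0.

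**Lemma 4.2.** *Suppose that the grading is integral, and that $R$ is integral over a subring generated by $e$ and by homogeneous weight vectors with $\langle\varpi,\gamma^\vee\rangle\le\frac12\deg$. Then $R[1/e]$ is generated by $e^{\pm1}$, $h$, and elements of $R_1+R_2$ of Kazhdan degree $1$.*

*Proof.* The Kazhdan degrees are non-negative. The part of Kazhdan degree zero is a normal graded domain, integral over $\mathbb C[e]$. It equals $\mathbb C[e]$, because $e$ is reduced.

Let $y$ be the fixed point with $e(y)=1$. The cotangent weights at $y$ are $0,2,1,\dots,1$, and the first two are given by $de$ and $dh$. The weight 1 space is spanned by differentials of functions $\psi$ of degree $i$ and $\gamma^\vee$-weight $i-1$. If $i\ge3$, a homogeneous integral equation shows that $\psi$ is nilpotent modulo $e$. So $e$ divides $\psi$, and we may replace $\psi$ by $\psi/e$. We conclude by the graded Nakayama lemma. ∎

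**Proposition 4.3.** *If the functions in $R_2$ have no common zero on $X^\circ$, then $X$ is a minimal nilpotent orbit closure.*

*Proof.* The ring $R$ is finite over the subring generated by $R_2$. By [Na2, Proposition 2], it follows that $\mathfrak g=R_2$ is semisimple and that the moment map is finite onto a nilpotent orbit closure. The abelian ideal $R_1\cdot R_1$ of $\mathfrak g$ vanishes, so $R_1=0$.

The grading is integral, as in [BK]. Indeed, take $x$ in the open orbit and an $\mathfrak{sl}_2$-triple for $\mu(x)$. The one-parameter group $\deg-h$ of this triple fixes $\mu(x)$, hence fixes $x$. So $\exp(2\pi i\deg)$ fixes $x$, and it is trivial because it commutes with $G$.

By Lemma 4.2, $\mu$ is an embedding on $\{e\ne0\}$. So the orbit of $y$ is open. As $\mu(y)$ is a long root vector, $\mu$ is finite and birational onto the normal variety $\overline{\mathcal O}_{\min}$. ∎

## 5. Structure of quasi-homogeneous cones

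Assume moreover that $X$ is quasi-homogeneous, with $G$ acting with finite kernel. By Proposition 4.3, we may assume that $\mu^{-1}(0)\ne\{0\}$.

### 5.A. A closed orbit in the zero fibre

Fix a maximal torus and a Borel subgroup $T\subset B$. Call $x_0\in\mu^{-1}(0)\setminus\{0\}$ *extreme* if $\mathbb C^\times x_0$ is $B$-stable. By Borel's fixed point theorem, every closed $G\times\mathbb C^\times$-stable subset of $\mu^{-1}(0)$ with a non-zero point contains an extreme point.

Fix one, and let $P=LP_u$ be the stabilizer of $\mathbb C^\times x_0$. The stabilizer of $x_0$ in $G\times\mathbb C^\times$ is the kernel of a character $(\chi,k)$ of $P\times\mathbb C^\times$, with $k>0$. We have $\chi\ne0$: otherwise $X^G$ would have dimension $\ge2$, whereas it embeds in $X/\!\!/G$, which has dimension $\le1$. Let $L_0\subset L$ and $P_0\subset P$ be the kernels of $\chi$.

By Borel–Weil and complete reducibility, $\chi$ is dominant with parabolic $P$. Moreover, for some $l\ge1$ there is a covariant $F:X\to V_{l\chi}$ of degree $lk$ with $F(x_0)=v_{l\chi}$. Let $F_0$ be its coordinate along $v_{l\chi}$.

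The local structure theorem [BLV] gives $\{F_0\ne0\}\simeq P_u^-\times S$, with $S\ni x_0$ affine and stable under $L\times\mathbb C^\times$. Let $\Sigma$ be the component through $x_0$ of $S\cap\mu^{-1}(\mathfrak p^-)$. It is a component of a Hamiltonian reduction by $P_u^-$, so it is smooth and symplectic. Its moment map $\mu_L$ is the $\mathfrak l$-component of $\mu$.

Let $\mathfrak l^{\rm reg}$ be the set of elements of $\mathfrak l$ acting invertibly on $\mathfrak g/\mathfrak l$. Where $\mu_L\in\mathfrak l^{\rm reg}$, a unique element of $P_u^-$ conjugates $\mu$ to $\mu_L$. This embeds $\mu_L^{-1}(\mathfrak l^{\rm reg})$ as an open subset of $\mu^{-1}(\mathfrak l^{\rm reg})$, without changing $F_0$. Note that $G\times_L\mu^{-1}(\mathfrak l^{\rm reg})\to X$ is étale.

**Lemma 5.1.** *We have $\Sigma\simeq L\times_{L_0}(\mathbb C\times N)$, where $N$ is a sum of standard representations of distinct symplectic simple factors of $L$. On $\mathbb C\times N$, the moment map is $\mu_L(t,v)=t\chi+\mu_N(v)$. Moreover $F_0=u^l$, where $u$ is the function on $\Sigma$ induced by $\chi$.*

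*Proof.* The image of $d\mu_L$ at $x_0$ is $\mathbb C\chi$, so $\mu_L^{-1}(\mathfrak l^{\rm reg})$ is non-empty. Hence $L\times\mathbb C^\times$ has a dense orbit in $\Sigma$. The orbit $\mathbb C^\times x_0$ is closed in $\Sigma$. By Luna's slice theorem [Lu], $\Sigma$ is the homogeneous vector bundle over this orbit with fibre $\mathbb C\oplus N$, where $N$ is the symplectic normal space. The coordinate $t$ on $\mathbb C$ is $L$-invariant of degree 2. So $L_0$ has an open orbit in $N$, and $\mu_N$ takes nilpotent values.

Let $\varpi$ be a highest weight of $N$ under $L_0^\circ$. It is non-zero, since there are no invariants. If $2\varpi$ were not a root, then $\mu_N(v_\varpi+v_{-\varpi})$ would be semisimple and non-zero for dual weight vectors $v_{\pm\varpi}$. So each summand is the standard representation of a symplectic factor. No factor occurs twice, since there are no invariants.

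The central part of $\mu_L$ is invariant of degree 2, so it is $t\chi$. The remaining part is a covariant on $\mathbb C\times N$, so it is a combination of the moment maps of the summands, with coefficients in $\mathbb C[t]$. These coefficients are homogeneous and equal to 1 at $t=0$, so they equal 1. Finally, a semi-invariant on $\Sigma$ is determined by its character, up to a scalar. ∎

If $\chi$ were trivial on a simple factor of $G$, that factor would act through a summand of $N$. The Casimir function of its long root $\mathbf{SL}_2$ would then vanish, contrary to Lemma 4.1. So $\chi$ is non-trivial on every simple factor, and there is at least one since $\dim X\geq4$. By Lemma 5.1, $X$ is quasi-homogeneous under the derived group. **We may therefore assume that $G=\prod G_i$ is semisimple and simply connected.**

Consider a summand of $N$, and let $\gamma$ be the long simple root of its symplectic factor. The stabilizer of $x_0$ in $T\times\mathbb C^\times$ acts on the highest weight vector by a character whose square is $(\gamma,2)$. This character is thus the restriction of a character
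$$\Big(\frac{\gamma+\delta\chi}{2},\ 1+\frac{\delta k}{2}\Big),\qquad\delta\in\{0,1\},\tag{5.1}$$
of $T\times\mathbb C^\times$. Call the summand *even* or *odd* according to $\delta$. If it is even, then $\gamma/2$ is a weight, so $\gamma$ is a long root of a factor $G_i$ of type $C$.

### 5.B. A model for the complement of a divisor

The function $f=(\mu,\mu)/(\chi,\chi)$ restricts to $t^2$ on $\Sigma$. Call $X$ *split* if $f$ is a square, and put $\tilde X=X$ in that case. Otherwise, let $\tilde X$ be the normalization of $X$ in $\mathbb C(X)(\sqrt f)$, with involution $\sigma$. In both cases $t=\sqrt f$ is a function on $\tilde X$.

Let $Z$ be the Hamiltonian reduction of $T^*G\times N$ by $P_0$, namely
$$Z=G\times_{P_0}\{(\xi,v)\in\mathfrak p\times N\mid\xi\equiv t\chi+\mu_N(v)\bmod\mathfrak p_u\text{ for some }t\in\mathbb C\}.$$
It is smooth and symplectic, with moment map $\mathrm{Ad}(g)\xi$. Put $Z_0=\{t=0\}$.

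**Lemma 5.2.** *There is a $G$-isomorphism $\tilde X_{t\ne0}\simeq Z_{t\ne0}=G\times_L\Sigma_{t\ne0}$ which preserves $t$, $\mu$ and $\omega$.*

*Proof.* The semisimple part of $\mu/t$ maps $\tilde X_{t\ne0}$ onto $G\chi=G/L$. The fibre over $\chi$ is smooth, affine and irreducible, and contains $\Sigma_{t\ne0}$ as an open subset. On this fibre, the Euler field does not preserve $t$, while the Hamiltonian field of $t$ preserves $t$ and vanishes nowhere. So all orbits of $L\times\mathbb C^\times$ have dimension $\ge2$, and the orbit $\{v=0\}$ is closed. It is the only closed orbit, because there is a dense one. Hence $\Sigma_{t\ne0}$ is the whole fibre.

The two symplectic forms agree because they have the same moment map and the $G$-orbits have codimension one. ∎

The central one-dimensional torus of $L$ with Lie algebra $\mathbb C\chi$ acts on $Z$ from the right, with Hamiltonian $\doteq t$. We call its effective quotient the *flow*. The covariant $\varphi[g,\xi,v]=gv_\chi$ has degree $k$. By (5.1), its flow weight is $j=2$ if $N$ has an odd summand, and $j=1$ otherwise. If $j=2$, the element $-1$ of the flow acts by $-1$ on the odd summands and trivially on the even ones.

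The flow components of $F$ correspond to the weight spaces of this torus in $V_{l\chi}$. The top component is $\varphi^l$.

For $t\ne0$, let $\Pi\in\mathrm{End}(V_\chi)$ be the spectral projector of $\mu$ onto the line $\mathbb C\varphi$. Let $D$ be its pole order along $Z_0$. Explicitly, for $\nu$ in the cone $\mathfrak n=\mathfrak p_u+\mu_N(N)$, we have
$$\Pi(\chi+\nu)=v_\chi\otimes\lambda_\nu,$$
where the covector $\lambda_\nu$ is polynomial in $\nu$, and $D$ is its degree.

**Lemma 5.3.** (a) *If $X$ is not split, then $V_\chi$ is self-dual, $k$ is an integer, $\varphi\otimes\sigma\varphi\doteq t^k\Pi$, and $R$ is integral over $\mathbb C[\mu,F]$.*

(b) *If $X$ is split, then $\varphi$ is regular on $X$. After changing the grading by a multiple of the flow, $k$ is an integer and there is a covariant $\varphi':X\to V_\chi^*$ of degree $k$ with $\varphi\otimes\varphi'\doteq t^k\Pi$. Moreover $R$ is integral over $\mathbb C[\mu,\varphi,\varphi']$.*

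*Proof.* Let $x_0'$ be another extreme point, with data $\chi',\Sigma',t',u'$. As $t'\chi'$ is conjugate to $t\chi$, the ratio $t'/t$ is a real constant. In the non-split case we can choose it positive.

Suppose that it is positive. Then $\Sigma'_{t'\ne0}=\Sigma_{t\ne0}$ by Lemma 5.2. The stabilizer $L_0$ of the closed orbit is the same for both, so $\chi'=\chi$ and $u'\doteq ut^i$ for an integer $i$. Regularity of $F_0$ on $\Sigma'$ gives $i\le0$, and by symmetry $i=0$. Thus $F(x_0')\ne0$.

(a) It follows that $\mu$ and $F$ have no common zero on $X^\circ$. The involution $\sigma$ inverts the flow, so $\chi$ is conjugate to $-\chi$ and $\sigma\varphi$ spans the eigenline opposite to $\varphi$. The pairing $\langle\varphi,\sigma\varphi\rangle$ is an invariant unit of degree $2k$ on $Z_{t\ne0}$. Hence it is $\doteq t^k$, with $k\in\mathbb Z$.

(b) The flow is generated by $\{t,\cdot\}$, so it acts on $X$. Thus $\varphi^l$ is regular, and so is $\varphi$. There is an extreme point with $t'/t<0$; otherwise $R$ would be integral over $\mathbb C[\mu,\varphi]$ and would have no negative flow weights. This point has $\chi'=-w_0\chi$ and gives $\varphi'$. The pairing $\langle\varphi,\varphi'\rangle$ is again an integral power of $t$. We change the grading so that $\deg\varphi=\deg\varphi'$. The new grading is positive, by integrality over $\mathbb C[\mu,\varphi,\varphi']$. ∎

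### 5.C. The divisor $f=0$

Let $\bar Z$ be the quotient of $Z$ by the flow, and $\bar Z_0$ the image of $Z_0$. Locally over $G/P$, the variety $\bar Z$ is the product of the $t$-line and a finite quotient of a smooth variety of dimension $2n-2$. The map $(\mu,t):\bar Z\to\mathfrak g\times\mathbb C$ is proper.

**Lemma 5.4.** *Every component $E$ of $\{t=0\}\subset\tilde X$ dominates $\bar Z_0$. In particular, $D\le k$ if $X$ is split.*

*Proof.* By properness, $\tilde X\dashrightarrow\bar Z$ is defined at the generic point of $E$. The form $(dt/t)\wedge\omega^{n-1}$ comes from $\bar Z$, and on the smooth local covers its only pole is a simple one along $t=0$. Its residue along $E$ would therefore vanish if $E$ did not dominate $\bar Z_0$; this can be checked after a finite cover.

But on $X^\circ$ this form is $\doteq(df/f)\wedge\omega^{n-1}$, and $\omega^{n-1}$ restricts non-trivially to every divisor. The last claim follows because $t^k\Pi$ is regular in the split case. ∎

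**Proposition 5.5.** *Suppose that $X$ is not split. There is $c\in\{1,2\}$ with the following properties.*

(a) *$D\equiv k\pmod{2j}$ and $D\le k+4j/c$.*

(b) *The term of top degree in $\lambda_\nu$ is $\doteq\eta^jv_{-\chi}^*$, where $\eta$ is a regular $G$-invariant function on $Z_0$ of flow weight $-2$. If $c=1$, then $\eta$ is the square of a regular function of flow weight $-1$.*

(c) *If $N=0$ and $c=2$, then $k=D-2$. Moreover, $X$ is the normalization $\mathcal Y(G,\chi)$ of the closure of the $G\times\mathbb C^\times$-orbit of $(\chi,v_\chi-v_{-\chi})$ in $\mathfrak g\oplus V_\chi$, where $\mathbb C^\times$ has weights $(2,D-2)$.*

(d) *If $N=0$ and $c=1$, then $\chi/2$ is not a weight.*

*Proof.* Let $\mathcal O$ be the local ring of $\bar Z$ along $\bar Z_0$. Let $w$ be a rational function on $Z$ of flow weight 1, with no zero or pole along $Z_0$. Then $\mathbb C[\tilde X]\subset\mathcal O[1/t][w^{\pm1}]$. Also $\omega^n=dt\wedge(dw/w)\wedge\Omega$, where $dt\wedge\Omega$ generates the canonical sheaf along $\bar Z_0$.

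• *First step: the valuations.* Let $\mathsf v$ be the valuation of a component of $\{t=0\}\subset\tilde X$. By Lemma 5.4, it dominates $\mathcal O$. The form $\omega^n$ vanishes to order 0 or 1 along $\mathsf v$, according as $\tilde X\to X$ is unramified or ramified there. The logarithmic form $\omega^n/t$ has at most a simple pole, and $\mathsf v(t)$ is odd in the ramified case. So $\mathsf v(t)=1$ in both cases.

Put $w'=w/t^{\mathsf v(w)}$. Over $\mathrm{Spec}\,\mathcal O[w'^{\pm1}]$, the valuation $\mathsf v$ has log discrepancy 1 or 2. In the unramified case, it is thus the Gauss valuation in the variable $w'$. In the ramified case, it is the order of vanishing at a closed point of the fibre $t=0$.

A ramified $\mathsf v$ exists, since $f$ is not a square. Compose the isomorphism of Lemma 5.2 with the flow by a power of $t$, so that $\mathsf v(w)=0$. The covariant $gv_\chi$ then becomes $\varphi_1=t^s\varphi$, with $s\in j\mathbb Z$.

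The involution $\sigma$ preserves $\mathsf v$ and acts trivially on its residue field, hence on $\mathbb C(\bar Z_0)$. So $\sigma(w)=q/w$ with $q\in\mathcal O^\times$. Every ramified valuation therefore vanishes on $w$, and is centred at a point of $\{t=0,\ w^2=q\}$. Let $c$ be the total degree of these centres over $\mathbb C(\bar Z_0)$.

There is no unramified component. Otherwise the Gauss valuations in $w/t^i$ and $w/t^{-i}$ would both occur for some $i$, giving $\mathbb C[\tilde X]\subset\mathcal O[w^{\pm1}]$. The centre of the ramified valuation on $\tilde X$ would then not be a divisor.

• *Second step: proof of (a) and (b).* Both $\varphi_1$ and $\sigma\varphi_1$ have order zero. So $\varphi_1\otimes\sigma\varphi_1\doteq t^D\Pi$, and $D=k+2s$.

Let $o$ be the pole order of $F$ along $Z_0$. Its top flow component gives $o\ge ls$. If $o>0$, then $t^oF$ modulo $t$ is a non-zero Laurent polynomial in $w$, with exponents in $[-jl,jl]$, which vanishes to order $\ge o$ at the centres. Thus $co\le2jl$. Hence $s\le2j/c$, which proves (a).

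Put $\eta=\sigma(w)/w=q/w^2$ modulo $t$. It does not depend on the choice of $w$, so it is $G$-invariant. We have $\sigma\varphi_1\equiv\eta^j\varphi_1$ modulo $t$. This gives the top term of $\lambda_\nu$, and shows that $\eta$ is regular. If $c=1$, then $q$ is a square in $\mathbb C(\bar Z_0)$, which proves (b).

• *Third step: proof of (c).* As $\eta=1$ at the centres, the $\sigma$-invariant covariant $b=(\varphi_1-\sigma\varphi_1)/t$ is regular on $X$. Its top coordinate on $\Sigma$ is $ut^{s-1}$, so $s\ge1$. By (a), $s=1$. We may thus take $F=b$, and $(\mu,b)$ is finite. It is birational onto its image, since the stabilizer of $(\chi,v_\chi-v_{-\chi})$ in $G$ is $L_0$.

• *Last step: proof of (d).* Suppose that $\chi=2\chi'$. Take for $w$ the top coordinate of $\varphi_1$. The field $K'=\mathbb C(\tilde X)(\sqrt w)$ is the function field of the model $Z$ for $\chi'$, which is a connected étale double cover of that for $\chi$.

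The product $w\sigma(w)$ is an extreme entry of $t^D\Pi$, up to a constant. It is thus the square of the corresponding entry for $\chi'$. So $K'/\mathbb C(X)$ is Galois of degree 4.

Since $c=1$, the divisor $f=0$ is irreducible. Its inertia group has order 2 and differs from $\mathrm{Gal}(K'/\mathbb C(\tilde X))$, because $\mathsf v(w)=0$. So the Galois group is $(\mathbb Z/2)^2$, and the fixed field of the inertia group is unramified in codimension one. It defines a connected étale double cover of $X^\circ$, a contradiction. ∎

### 5.D. The case $k\le2$

The *level* of a root $\alpha$ is $\ell(\alpha)=\langle\chi,\alpha^\vee\rangle$. Let $\chi_i$ be the component of $\chi$ on $G_i$, and let $a_i\ge1$ be the level of the highest root $\theta_i$.

**Proposition 5.6.** *If $k\le2$, then $X$ is a minimal nilpotent orbit closure.*

*Proof.* By Proposition 4.3, it suffices to find, for each extreme point $x_0$, an element of $R_1$ or $R_2$ which does not vanish at $x_0$. In the split case, $\varphi$ and $\varphi'$ provide one. Assume that $X$ is not split.

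Suppose first that some $a_i<k$, so that $a_i=1$ and $k=2$. The grading is integral by (5.1), and Lemma 4.2 applies to $\theta_i$. The quantity $2\langle\varpi,\theta_i^\vee\rangle-\deg$ is zero on $F_0$, positive on $e$, and non-positive on the other generators given by that lemma. So $F_0$ is a polynomial in these generators without negative powers of $e$. As $F_0(x_0)\ne0$, we are done.

Suppose now that all $a_i\ge k$. Grade $R$ by $(\chi,\chi)\deg/k-(\chi,\varpi)$. This is non-negative on the coordinates of $F$, and zero only on $F_0$. Since $2(\chi,\chi)\ge a_i(\chi,\theta_i)$, it is also non-negative on the coordinates of $\mu$, and zero on at most one of them. So the part $R^0$ of degree zero has dimension $\le2$, and $x_0\in\mathrm{Spec}\,R^0$.

As a ring of torus invariants, $R^0$ has rational singularities [Bo]. Hence $\mathrm{Proj}\,R^0$ is a point or $\mathbb P^1$. Since $\mu$ has degree 2 and $k$ divides 2, all stabilizers of dilations on $X^\circ$ act trivially in degree 2. So $\mathcal O(2)$ is an ample line bundle on $\mathrm{Proj}\,R^0$, and it has no base point. ∎

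## 6. Two inequalities

Assume from now on that $k\ge3$. Call $\chi_i$ *pure* if every long root of $G_i$ has level $0$ or $\pm a_i$. In that case $\chi_i/a_i$ is a weight, because the coroots of the long roots span the coroot lattice.

### 6.A. An upper bound for $k$

**Proposition 6.1.** *If $a_i<k$, then $a_i=k-1$ and $\chi_i$ is pure. If $a_i=k$, then the long roots of $G_i$ of positive level have level $\ge k-2$. If $a_i\le k$, then $G_i$ contributes no even summand to $N$.*

*Proof.* Assume $a_i\le k$. Let $\gamma$ be a long root of $G_i$ which either has positive level or belongs to an even summand. Put $\kappa=k-\ell(\gamma)$, and suppose that $\kappa>0$.

By Lemma 5.3, the Kazhdan degrees for $\gamma$ are non-negative on $R$. If $a_i<k$, the part of degree zero is integral over $\mathbb C[e]$. The element $g=\exp(2\pi i/\kappa)$ of the Kazhdan group fixes $x_0$. Let $C$ be the component through $x_0$ of its fixed locus in $X^\circ$.

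The function $e$ is not identically zero on $C$. If $\ell(\gamma)>0$, this is because the image of $d\mu$ at $x_0$ is $\mathbb C\chi\oplus\mathfrak p_u$, so that $de$ is a non-zero $g$-invariant covector. For an even summand, it is because $C$ contains the highest weight line of that summand, by (5.1).

A point of $C$ with $e\ne0$ has a Kazhdan limit $y\in C$. The weights on $T_yX$ are non-negative and symmetric about 1, so they lie in $[0,2]$. Those on $T_yC$ are multiples of $\kappa$. They are not all zero, since $x_0$ is not fixed. Hence $\kappa\le2$. This proves the last two statements.

Suppose that $a_i<k$ and $\kappa=2$. The weights $0$ and $2$ on $T_yX$ have multiplicity one, so $\dim C\le2$. But $g$ is now symplectic, and $T_{x_0}C$ contains the isotropic plane spanned by the Euler vector and $\mathfrak g_{-\gamma}\cdot x_0$. So $\dim C\ge4$, a contradiction. Thus $\kappa=1$ for every long root of positive level. ∎

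### 6.B. Lower bounds for $D$

The covector $\lambda_\nu$ is a translate of $v_\chi^*$ by an element of $P_u$, so it is multiplicative under Cartan products. Hence $D=\sum D_i$, with one term $D_i=D(\chi_i)$ for each $G_i$. Also $D(p\psi)=pD(\psi)$ whenever $\chi$ or $\chi_i$ is a multiple $p\psi$ of a weight $\psi$. The description of the top term in Proposition 5.5(b) passes to $\chi_i$ and to $\psi$.

**Lemma 6.2.** *Let $\beta_1,\dots,\beta_s$ be linearly independent roots of $G_i$, no two of which differ by a root. Suppose that they have positive level, except that one may be the root $\gamma$ of a summand of $N$. Let $\Delta'$ be the root system with this base, and $w_0'$ its longest element. Then*
$$D_i\ge\sum_{\alpha\in\Delta'_+}\ell(\alpha).$$
*If $X$ is not split and equality holds, then $w_0'\chi_i=-\chi_i$.*

*Proof.* Let $\nu=\sum e_{\beta_p}\in\mathfrak n$. It is a principal nilpotent element of the corresponding reductive subalgebra $\mathfrak g'\supset\mathfrak t$. Let $V'$ be the $\mathfrak g'$-module generated by $v_{\chi_i}$. The restriction of $\lambda_\nu$ to $V'$ is a highest weight covector for some Borel subalgebra of $\mathfrak g'$ containing $\chi+\nu$.

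Every such Borel subalgebra is opposite to $\mathfrak b'^-$. Indeed, by the Bruhat decomposition we may conjugate it to $w\mathfrak b'$ by a lower unipotent element. This keeps $\chi+\nu$ in $\nu+\mathfrak b'^-$, which forces $w=1$.

So $\lambda_\nu$ is non-zero on the lowest weight vector of $V'$. As $\nu$ is scaled, this value is homogeneous of degree $\mathrm{ht}(\chi_i-w'_0\chi_i)=\sum_{\Delta'_+}\ell(\alpha)$. The last claim follows from Proposition 5.5(b). ∎

**Lemma 6.3.** (a) *We have $D_i\ge a_i$. If $\chi_i$ is not pure, then $D_i\ge2a_i$, and $D_i>3a_i$ in type $C$.*

(b) *If $G_i$ contributes to $N$, then $D_i\ge2a_i$.*

(c) *If $G_i$ contributes to $N$ and $X$ is not split, then $D_i\ge3a_i$, except possibly when $\chi_i$ is not pure, $a_i\equiv2\pmod4$ and $D_i\ge5a_i/2$.*

*Proof.* (a) The root $\theta_i$ gives the first bound. Suppose that $\chi_i$ is not pure. In type $C$, which includes $B_2$, choose a long root $2\epsilon_p$ with $0<\ell(2\epsilon_p)<a_i$. The base $\{\epsilon_1-\epsilon_p,2\epsilon_p\}$ gives the bound $3a_i+\ell(2\epsilon_p)$.

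In the other types, the long roots form an irreducible simply laced system. Those of positive level span a nilradical of nilpotency class $\ge2$. So $\theta_i$ is a sum of two of them, and this $A_2$ gives $2a_i$. If the class is $\ge3$, then $\theta_i$ is a sum of three of them. These form a base of type $A_3$, which gives at least $3a_i$.

(b), (c) Let $\gamma$ be the root of a summand. Suppose first that $\chi_i=a_i\psi$ is pure. As $e_\gamma$ acts non-trivially on $\mathfrak p_u$, some root $\alpha$ of positive level begins a non-trivial $\gamma$-string. The base $\{\alpha,\gamma\}$ gives $D(\psi)\ge2$. Equality requires type $A_2$ with labels $(1,0)$, and then $w_0'\psi\ne-\psi$. So $D(\psi)\geq3$ in the non-split case.

By (a), it remains to prove (c) when $\chi_i$ is not pure, $G_i$ is not of type $C$, and the class is exactly 2. If $\gamma$ is long, it is orthogonal to all long roots of level zero other than $\pm\gamma$. Adding it to the nilradical raises the class to at least 3, and the $A_3$ argument gives $3a_i$.

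If $\gamma$ is short, its symplectic factor is $\mathbf{SL}_2$. The reflection $s_\gamma$ exchanges two simple roots $\beta,\beta'$ of the long root system, with $(\beta,\gamma)<0$, say. They are not orthogonal to $\gamma$, so they have the same positive level $p$. Since the class is 2, all other simple long roots have level zero. Thus $a_i=2p$ and $\chi_i=p\psi$ for a weight $\psi$. By (5.1), $p$ is odd, because $\gamma/2$ is not a weight.

Both the $A_2$ of (a) and the base $\{\beta,\gamma\}$ give $D(\psi)\ge4$. If equality held, the first would force $\psi$ to be a long root, and the second would force it to be a short root. So $D(\psi)\ge5$. ∎

**Lemma 6.4.** *Suppose that $N=0$ and that $\chi$ is a multiple of a weight $\psi$. If $D(\psi)=1$, then $G/P=\mathbb P(V_\psi)$, and this is $\mathbb P^1$ when $X$ is not split. If $D(\psi)=2$ and $X$ is not split, then $G/P$ has codimension $\le1$ in $\mathbb P(V_\psi)$. The same holds for each factor $G_i$.*

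*Proof.* The map $\nu\mapsto\lambda_\nu$ identifies $\mathfrak p_u$ with an open cell in the closed orbit of $\mathbb P(V_\psi^*)$, so its image spans $V_\psi^*$. If it has degree 1, then $\dim V_\psi\le\dim\mathfrak p_u+1$. In the non-split case, its top term has only one non-zero coordinate. This gives $\dim\mathfrak p_u=1$ in degree 1, and $\dim V_\psi\le\dim\mathfrak p_u+2$ in degree 2. ∎

## 7. Proof of Theorem 1.2

By Propositions 4.3 and 5.6, we may assume $k\ge3$. By Proposition 6.1, every $a_i$ is at least $k-1\ge2$, and $a_i\ge k$ if $\chi_i$ is not pure.

• *First step: the split case.* Here $D\le k$. So $G$ is simple and $D\le a+1<2a$, where $a=a_1$. By Lemmas 6.3 and 6.4, we have $N=0$ and $\chi=a\psi$, with $D(\psi)=1$ and $G/P=\mathbb P(V)$ for $V=V_\psi$. Thus $k=a$ or $k=a+1$.

The model $Z=T^*(Gv_\chi)$ is the quotient of $T^*(V\setminus0)$ by $\mathbb Z/a$. In coordinates $(x,y)\in V\times V^*$, we have
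$$t\doteq\langle x,y\rangle,\qquad\varphi=x^a,\qquad\varphi'\doteq t^{k-a}y^a.$$
The entries of $x\otimes y$ are regular on $\bar Z$, so they are integral over $\mathbb C[\mu,t]$. Hence $R$ is the normalization of $\mathbb C[x\otimes y,\ x^a,\ t^{k-a}y^a]$.

For $k=a$ this gives $(V\times V^*)/(\mathbb Z/a)$, whose local fundamental group is not trivial. For $k=a+1$ it gives $\mathcal H(n,a)$.

In the remaining steps, $X$ is not split.

• *Second step: $N=0$.* Suppose that $G_i$ contributes to $N$. We have $D\le k+8$ by Proposition 5.5(a). In the exceptional case of Lemma 6.3(c), we have $a_i\ge k$ and $a_i\ge6$. Then $D\ge a_i+9\geq k+9$, which is impossible.

So $3a_i\le k+8$. With $a_i\ge k-1$, this gives $k\le5$ and $a_i\le k$. By Proposition 6.1, all summands of $N$ are odd. Hence $j=2$, and the element $-1$ of the flow acts as $v\mapsto-v$.

Give $\mathfrak p_u$ degree 2 and $N$ degree 1. Then $\eta$ restricts to a homogeneous polynomial of degree $D$ on $\mathfrak p_u\times N$. It is even in $v$, so $D$ is even. As $D\equiv k\pmod 4$, we get $k=4$ and $4\mid D$. Now $D\ge3a_i\ge9>k+4$, so $c=1$. Then $\sqrt\eta$ is odd in $v$, so its degree $D/2$ is odd. This is a contradiction.

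• *Third step: $c=2$.* Suppose that $c=1$, so that $D\le k+4$. The polynomial $\eta$ on $\mathfrak p_u$ is a square. It is a product of polynomials $\eta_i$ of degree $D_i$ in disjoint sets of variables, so each $\eta_i$ is a square. Hence $D$ and $k$ are even, and $k\ge4$. We show that each $\chi_i/2$ is a weight, contrary to Proposition 5.5(d).

Suppose that $\chi_i=a_i\psi$ is pure with $a_i$ odd. Then $\eta_i=\eta_0^{a_i}$, where $\eta_0$ is a square of degree $D(\psi)$. As $a_iD(\psi)\le a_i+5$ and $a_i\ge3$, we get $D(\psi)=2$. So $\sqrt{\eta_0}$ is a $P$-semi-invariant linear form on $\mathfrak p_u$ of weight $\psi$, and $\psi$ is a simple root. A simple root is dominant only for $\mathbf{SL}_2$, where $\langle\psi,\theta^\vee\rangle=2$ rather than 1. So $a_i$ is even.

Suppose that $\chi_i$ is not pure. Then $2k\le2a_i\le k+4$. So $a_i=k=4$, and $G_i$ is not of type $C$. By Proposition 6.1, the positive levels of long roots are at least 2. A long root of level 3 is not central in the nilradical of the long root system, so it would produce a root of level $\ge5$. Hence all long roots have even level, as required.

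• *Last step: conclusion.* We now have $X\simeq\mathcal Y(G,\chi)$ and $D=k+2$, by Proposition 5.5(c). Since $D_i\ge a_i\ge k-1$, there are at most two simple factors.

If there are two, then $k\le4$ and $D_i\le3<2a_i$. By Lemmas 6.3 and 6.4, we get $G=\mathbf{SL}_2^2$. Up to order, $\chi=(2,3)$ or $\chi=(3,3)$. The first case gives $\mathcal Y(2,3)$.

If $G$ is simple, then $\chi$ is pure, because $2k>k+2$. Write $\chi=a\psi$. If $D(\psi)=1$, then $G=\mathbf{SL}_2$ and $X\simeq\mathcal Y(d)$ with $d=k+2\ge5$. Otherwise $aD(\psi)=k+2$ with $a\ge k-1\ge2$ and $D(\psi)\geq2$, which forces $a=3$, $k=4$ and $D(\psi)=2$.

In both remaining cases we have $\chi=3\psi$, with $\psi$ indivisible, $D(\psi)=2$ and $k=4$. Since $\langle\varphi,\sigma\varphi\rangle\doteq t^4$ is $\sigma$-invariant, $V_\chi$ is orthogonal, and hence so is $V_\psi=\mathbb C^m$. By Lemma 6.4, $G/P$ is the quadric in $\mathbb P^{m-1}$, and $m\ge4$. So $G$ is transitive on pairs of non-orthogonal isotropic lines, and $L$ scales $v_\psi$. By Proposition 2.7, $\mathcal W(m)$ is quasi-homogeneous under $G$.

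We apply the preceding analysis to $\mathcal W(m)$ itself. Its functions of degree 2 form $\Lambda^2\mathbb C^m$, which contains no $G$-invariant. It has none of degree 1. So it is singular and not split. The point $(x\otimes v_\psi,\,y^3)$ is extreme. The covariant $c(v,v,v)$ has degree 4, and at this point it takes the value $v_\psi^3$, up to a non-zero constant.

The character $(3\psi,4)$ is thus a multiple of the character attached to this extreme point. The two are equal, since 3 and 4 are coprime. By the second and third steps and Proposition 5.5(c), we get $\mathcal W(m)\simeq\mathcal Y(G,3\psi)\simeq X$. ∎

## 8. Complements

### 8.A. Dimension four

In dimension 4, the hypothesis of a dense orbit can be weakened. This gives a converse to Theorem 1.1.

**Corollary 8.1.** *Let $X$ be a singular cone of dimension $4$ with trivial local fundamental group. Suppose that $\mathbf{SL}_2$ acts non-trivially and symplectically on $X$, commuting with $\mathbb C^\times$. Then $X$ is $\overline{\mathcal O}{}^{\mathfrak{sl}_3}_{\min}$, or $\mathcal H(2,a)$ with $a\ge2$, or $\mathcal Y(d)$ with $d\ge5$.*

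*Proof.* By Lemma 4.1, the Casimir function is non-zero. So the moment map is dominant, and the general $\mathbf{SL}_2$-orbit has dimension 3. Dilations scale the Casimir function, so $X$ is quasi-homogeneous. ∎

### 8.B. Beyond a dense orbit

We do not classify cones without a dense orbit. Theorem 1.3 shows that no argument based on symmetries alone can do so in dimensions 6 and 8.

The construction of §3 does not extend to higher dimensions simply by adding factors. With six factors, the moment map equation has non-zero semisimple solutions fixed by a torus. With seven, it has semistable solutions fixed by $-1$.

**Question.** *Are there isolated symplectic singularities of arbitrarily large dimension with trivial local fundamental group and no symplectic torus action?*
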